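\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{The fourth-order Yamabe problem on CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the fourth-order CR Yamabe problem on every compact strictly pseudoconvex CR manifold $N$ of dimension at least five whose invariants $Y_1(N)$ and $Y_2(N)$ are nonnegative: $Y_2(N)$ is attained, and every minimizer defines a smooth contact form of constant $Q$-curvature. The main step is a strong maximum principle for the fourth-order CR GJMS operator, with no assumption on the torsion. The Riemannian proofs of Gursky--Malchiodi and Hang--Yang rest on a pointwise relation between $Q$-curvature and scalar curvature, which we show to be false in CR geometry. We replace it by a spectral one.
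\end{abstract}
\maketitle

\section{Introduction}
The purpose of this paper is to solve the fourth-order CR Yamabe problem in the nonnegative case; this is Theorem \ref{yamabe} below. To do so we prove a strong maximum principle for the fourth-order CR GJMS operator.

Throughout, $N$ is a compact connected strictly pseudoconvex CR manifold without boundary, of dimension $2n+1\geqslant 5$, and functions are real-valued. For a contact form $\theta$, let $d\zeta=\theta\wedge d\theta^n$ and let $P_k^\theta$, $1\leqslant k\leqslant n$, be the CR GJMS operator of order $2k$ \cite{GG05}. The numbers
\[
Y_k(N)=\inf\left\{\int_N uP^\theta_ku\,d\zeta\;;\ u\in S^{k,2}(N),\ \int_N|u|^{\frac{2n+2}{n+1-k}}d\zeta=1\right\}
\]
are CR invariants. Here $S^{k,2}(N)$ is the Folland--Stein space. The case $k=1$ is the CR Yamabe problem of Jerison and Lee \cite{JL87,JL89}. On the sphere, Frank and Lieb \cite{FL12} found all minimizers for every $k$.

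For $k\geqslant2$, Yan \cite{Yan23} proved that $Y_k(N)$ is attained if $Y_k(N)<Y_k(S^{2n+1})$. That work does not determine when the strict inequality holds. It also leaves open whether the minimizer is positive \cite[Remark 6.1]{Yan23}, and only a positive minimizer defines a contact form. We address both questions for $k=2$. We call $P_2^\theta$ the CR Paneitz operator and define the $Q$-curvature by $P_2^\theta1=\frac{n-1}2Q^\theta$. If $u>0$ and $\hat\theta=u^{\frac2{n-1}}\theta$, then
\begin{equation}\label{cov}
P_2^\theta u=\frac{n-1}{2}\,Q^{\hat\theta}\,u^{\frac{n+3}{n-1}}.
\end{equation}

Our results are modeled on the Riemannian theory in dimension at least five. Gursky and Malchiodi \cite{GM15} proved a strong maximum principle for the Paneitz operator, and solved the constant $Q$-curvature problem, when $R\geqslant0$, $Q\geqslant0$ and $Q\not\equiv0$. Hang and Yang \cite{HY15,HY16} replaced $R\geqslant 0$ by positivity of the Yamabe constant. Gursky, Hang and Lin \cite{GHL16} showed in dimension at least six that it suffices to assume that the Yamabe constant and the Paneitz operator are positive. Li \cite{Li26} recently covered dimension five as well; see also \cite{Han26}.

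These arguments use the fact that the Riemannian $Q$-curvature is a multiple of $\Delta R$ plus terms quadratic in the curvature. In \cite{GM15}, for instance, this shows that $Q\geqslant0$ keeps $R$ positive along a path of conformal metrics. The CR $Q$-curvature contains in addition the term $\im\nabla^\alpha\nabla^\beta A_{\alpha\beta}$, where $A$ is the torsion. This term has the same order as $\Delta_bR$ and has no sign. The obstruction is real: arbitrarily close to the standard CR sphere there are CR structures which carry a contact form with $Q>0$ whose Webster curvature is negative somewhere (Proposition \ref{fail}).

Our first result says that the maximum principle holds nevertheless.

\begin{theorem}\label{smp}
Suppose that $Y_1(N)\geqslant0$ and $Y_2(N)>0$, and let $\theta$ be any contact form.
\begin{enumerate}
\item If $u\in C^\infty(N)$ and $P_2^\theta u\geqslant0$, then $u>0$ or $u\equiv0$.
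\item The Green function of $P_2^\theta$ is strictly positive.
\item If $Q^\theta\geqslant0$, then the operator $\Delta_b+\frac{n+1}2R$ is positive definite.
\end{enumerate}
\end{theorem}

Part (3) is the substitute for $R>0$. The coefficient of $R$ is much larger than in the CR Yamabe operator $\Delta_b+\frac n{2(n+1)}R$, and the condition depends on $\theta$.

Together with a positive mass theorem for $P_2^\theta$ on spherical manifolds (Proposition \ref{mass}), Theorem \ref{smp} leads to the solution of the variational problem.

\begin{theorem}\label{yamabe}
Suppose that $Y_1(N)\geqslant0$ and $Y_2(N)\geqslant0$. Then $Y_2(N)<Y_2(S^{2n+1})$ unless $N$ is CR equivalent to $S^{2n+1}$. The infimum $Y_2(N)$ is attained, and every minimizer $u$ is smooth and nowhere zero. In particular, $|u|^{\frac2{n-1}}\theta$ is a smooth contact form of constant $Q$-curvature.
\end{theorem}

The hypotheses can be characterized in terms of curvature.

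\begin{theorem}\label{char}
We have $Y_1(N)\geqslant0$ and $Y_2(N)\geqslant0$ if and only if there is a contact form $\theta$ such that
\begin{equation}\label{good}
Q^\theta\geqslant0\quad\text{and the operator}\quad \Delta_b+\tfrac{n+1}2R\quad\text{is nonnegative}.
\end{equation}
Let $\theta$ be such a form. If $Q^\theta\not\equiv0$, then $Y_1(N)>0$ and $Y_2(N)>0$. If $Q^\theta\equiv0$, then $Y_2(N)=0$ and $\ker P_2^\theta$ consists of the constants.
\end{theorem}

In particular, we obtain the CR version of the theorem of Gursky and Malchiodi.

\begin{corollary}\label{GM}
Suppose that some contact form has $R\geqslant0$, $Q\geqslant0$ and $Q\not\equiv0$. Then $P_2^\theta$ is positive definite, satisfies the strong maximum principle, and has a positive Green function. Moreover, $Y_2(N)$ is attained by a contact form of constant positive $Q$-curvature.
\end{corollary}

\begin{remark}
Corollary \ref{GM} applies to Sasaki--Einstein manifolds and to their small CR deformations. On a Sasaki--Einstein manifold $P_2^\theta$ is a product of two second-order operators \cite{Tak18}. The factors have principal parts $\frac12(\Delta_b\pm iT)$ and are not real, so even there the factorization does not give a maximum principle.
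\end{remark}

\begin{remark}
The assumption $Y_1(N)\geqslant0$ cannot simply be dropped; see Proposition \ref{neg}. We do not treat $k\geqslant3$. In Riemannian geometry there is a counterexample to a maximum principle of this type in order six \cite{GLW26}. We also do not decide whether $Y_1(N)>0$ and $Q>0$ alone imply $Y_2(N)>0$.
\end{remark}

The proof of Theorem \ref{smp} has three ingredients. Write $L=\frac12(\Delta_b+\frac{n+1}2R)$. First, if $Lw=0$ and $w>0$, then $\int wQ\,d\zeta\leqslant0$. In this integral the torsion term can be absorbed by a weighted Bochner formula. Consequently the first eigenvalue of $L$ cannot cross zero along a path of contact forms with $Q>0$. Second, the condition $L\geqslant 0$ bounds a large negative power of the conformal factor in $L^1$, so the conformal factor cannot develop a zero along such a path. Third, we find a starting point for the path by a degree argument. The homotopy adds to $Q$ a term in the range of $L$, which does not affect the first step.

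Section 2 fixes notation and recalls the results that we quote. The weighted inequality for $Q$ is proved in Section 3. In Section 4 we show that (\ref{good}) makes $P_2^\theta$ nonnegative. Theorems \ref{smp} and \ref{char} are proved in Section 5, and Theorem \ref{yamabe} in Section 6. Section 7 contains the two examples mentioned above.

\section{Preliminaries}
\subsection{Pseudohermitian invariants}
We use the conventions of \cite{Lee88,GG05,CY13}. Thus $d\theta=ih_{\alpha\bar\beta}\theta^\alpha\wedge\theta^{\bar\beta}$, $T$ is the Reeb field, and $\nabla$ is the Tanaka--Webster connection, with torsion $A_{\alpha\beta}$, Ricci tensor $R_{\alpha\bar\beta}$ and scalar curvature $R$. Define $J$, $B$ and the trace-free Hermitian tensor $E$ by
\[
J=\frac R{2(n+1)},\qquad B_{\alpha\beta}=iA_{\alpha\beta},\qquad R_{\alpha\bar\beta}=(n+2)E_{\alpha\bar\beta}+\frac{2(n+1)}nJh_{\alpha\bar\beta}.
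\]
We write $\Delta f=\re\nabla^\alpha\nabla_\alpha f=-\frac12\Delta_bf$ and $|\partial f|^2=f_\alpha f^\alpha$, so that $\int f\Delta f=-\int|\partial f|^2$. Integrals are over $N$ with respect to $d\zeta$ unless indicated otherwise. A dot denotes the real part of the Hermitian product of two tensors of the same type, and $|B|^2=B\cdot B=A_{\alpha\beta}A^{\alpha\beta}$. If $\hat\theta=e^\Upsilon\theta$, then
\begin{equation}\label{change}
\begin{gathered}
e^\Upsilon\hat J=J-\Delta\Upsilon-\frac n2|\partial\Upsilon|^2,\qquad e^\Upsilon\hat\Delta v=\Delta v+n\re\Upsilon^\alpha v_\alpha,\\
\hat B_{\alpha\beta}=B_{\alpha\beta}-\nabla_\beta\nabla_\alpha\Upsilon+\Upsilon_\alpha\Upsilon_\beta .
\end{gathered}
\end{equation}

Given a smooth function $f$, we put
\begin{equation}\label{notation}
\begin{gathered}
x=\Delta f,\qquad y=|\partial f|^2,\qquad \tau=\frac n2Tf,\qquad H_{\alpha\beta}=\nabla_\beta\nabla_\alpha f,\qquad U_{\alpha\beta}=f_\alpha f_\beta,\\
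F_{\alpha\bar\beta}=\nabla_{\bar\beta}\nabla_\alpha f-\frac{x+i\tau}nh_{\alpha\bar\beta},\qquad V_{\alpha\bar\beta}=f_\alpha f_{\bar\beta}-\frac ynh_{\alpha\bar\beta}.
\end{gathered}
\end{equation}
The tensors $F$ and $V$ are Hermitian and trace-free. Moreover $|U|=y$, $|V|^2=\frac{n-1}ny^2$ and $\nabla_\alpha f^\alpha=x-i\tau$. The commutation relations \cite[Lemma 2.3]{Lee88} give
\begin{align}
\nabla^\beta H_{\alpha\beta}&=\nabla_\alpha\Big(x+\frac{n+2}ni\tau\Big)-B_{\alpha\beta}f^\beta+R_{\alpha\bar\beta}f^{\bar\beta},\label{divH}\\
\frac n{n-1}\nabla^{\bar\beta}F_{\alpha\bar\beta}&=\nabla_\alpha(x-i\tau)+nB_{\alpha\beta}f^\beta,\label{divF}\\
\nabla_\alpha y&=H_{\alpha\beta}f^\beta+F_{\alpha\bar\beta}f^{\bar\beta}+\frac{x-i\tau}nf_\alpha.\label{grady}
\end{align}
Identity (\ref{divF}) is due to Graham and Lee \cite{GL88}.

\subsection{The CR Paneitz operator}
We normalize $P_1=-\Delta+\frac n2J$, and we take $P_2$ to be one quarter of the operator computed in \cite[Section 4]{CY13}. It is real and formally self-adjoint. In the notation (\ref{notation}),
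\begin{equation}\label{energy}
\int fP_2f=\int\Big(x^2-\frac{\tau^2}{n^2}-B\cdot U-E\cdot V+\frac{n^2-1}nJy+\frac{n-1}2Qf^2\Big),
\end{equation}
where
\begin{equation}\label{Q}
\begin{split}
Q={}&-\frac{(n+1)^2}{n(n+2)}\Delta J+\frac1{n(n+2)}\re\nabla^\alpha\nabla^\beta B_{\alpha\beta}\\
&-\frac{n-1}{2n}|B|^2-\frac{n+1}{2n}|E|^2+\frac{(n-1)(n+1)^2}{2n^2}J^2 .
\end{split}
\end{equation}

The principal part of $P_2$ is $\frac14(\Delta_b+iT)(\Delta_b-iT)$. Since $n\geqslant2$, it follows that $P_2$ has a parametrix of order $-4$ in the Heisenberg calculus. We use the following standard consequences \cite{FS74,Pon08}; see also \cite{McD24} for the $L^q$ theory. If $1<q<\infty$ and $P_2u\in S^{m,q}$, then $u\in S^{m+4,q}$ and
\begin{equation}\label{Lq}
\|u\|_{S^{m+4,q}}\leqslant C\big(\|P_2u\|_{S^{m,q}}+\|u\|_q\big).
\end{equation}
G\aa rding's inequality holds on $S^{2,2}$, so $Y_2(N)$ has the sign of the first eigenvalue of $P_2$. If $P_2$ is invertible, its Green function $G$ is symmetric, smooth off the diagonal, and $O(d^{2-2n})$, where $d$ is the Carnot--Carath\'eodory distance.

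We set
\[
\kappa=\frac{(n+1)^2}2,\qquad L=-\Delta+\kappa J=\frac12\Big(\Delta_b+\frac{n+1}2R\Big).
\]
For smooth $W$, the first eigenvalue of $L-W$ has a smooth positive eigenfunction, by subellipticity and Bony's maximum principle.

\subsection{Known results on $Y_1$ and $Y_2$}
Let $p=\frac{2n+2}{n-1}$, and let $p'=\frac{2n+2}{n+3}$ be the dual exponent. On the Heisenberg group $(\H^n,\theta_c)$ let $\rho=(|z|^4+t^2)^{1/4}$. There are constants $\gamma_1,\gamma_2>0$ with $P_1\rho^{-2n}=\gamma_1\delta_0$ and $P_2\rho^{2-2n}=\gamma_2\delta_0$; see \cite{BFM13}. We call $N$ spherical if it is locally CR equivalent to $S^{2n+1}$.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite{JL87,JL89} If $N$ is not spherical, then $Y_1(N)<Y_1(S^{2n+1})$, and $Y_1(N)$ is attained by a smooth positive function.
\item \cite{FL12} On the standard sphere, $Y_1$ and $Y_2$ are attained by constants. On $\H^n$,
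\[
\frac1{\gamma_2}\iint\frac{f(\xi)f(\eta)}{\rho(\eta^{-1}\xi)^{2n-2}}\leqslant\frac{\|f\|_{p'}^2}{Y_2(S^{2n+1})},
\]
with equality for $f_\epsilon=\epsilon^{n+3}\big((\epsilon^2+|z|^2)^2+t^2\big)^{-\frac{n+3}2}$, $\epsilon>0$.
\item \cite[Theorem 1.8 and Lemma 6.2]{Yan23} If $Y_2(N)<Y_2(S^{2n+1})$, then $Y_2(N)$ is attained in $S^{2,2}(N)$. Every minimizer of $Y_2(N)$ belongs to $L^r(N)$ for all $r<\infty$.
\end{enumerate}
\end{theorem}

\section{A weighted inequality for the $Q$-curvature}
The rest of the paper depends on the next proposition. Section 5 uses only the case $W=0$. The potential $W$ is needed in Section 4.

\begin{proposition}\label{key}
Let $W$ be a smooth function with $|W|\leqslant\frac23(|B|+|E|)$, and let $w$ be a smooth positive solution of $Lw=Ww$. Then
\[
\int wQ\leqslant-c_n\int w\big(J^2+|B|^2+|E|^2\big),
\]
where $c_n>0$ depends only on $n$.
\end{proposition}

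We write $w=e^f$ and use the notation (\ref{notation}). Put $X=x+y=w^{-1}\Delta w$ and $\langle\varphi\rangle=\int w\varphi$. We first derive a weighted Bochner formula in which $Tf$ does not appear.

\begin{lemma}\label{bochner}
For every smooth $f$,
\[
\begin{split}
0=\Big\langle&\Big|H-\frac Un\Big|^2+\frac{n+2}{n-1}\Big|F+\frac V{2n}\Big|^2+(n+1)B\cdot U+(n+2)E\cdot V\\
&-\frac{2(n+1)}nX^2+\frac{n+1}{n^2}\big((n-2)X+2nJ\big)y+\frac{4n^2+3n-2}{4n^3}y^2\Big\rangle.
\end{split}
\]
\end{lemma}

\begin{proof}
Adding $\frac{n+2}n$ times (\ref{divF}) to (\ref{divH}) eliminates $\tau$:
\[
\nabla^\beta H_{\alpha\beta}+\frac{n+2}{n-1}\nabla^{\bar\beta}F_{\alpha\bar\beta}=\frac{2(n+1)}n\nabla_\alpha x+(n+1)B_{\alpha\beta}f^\beta+R_{\alpha\bar\beta}f^{\bar\beta}.
\]
Contract with $e^ff^\alpha$, integrate by parts and take real parts. This gives
\begin{equation}\label{I1}
\begin{split}
0=\Big\langle&|H|^2+H\cdot U+\frac{n+2}{n-1}\big(|F|^2+F\cdot V\big)+(n+1)B\cdot U\\
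&+(n+2)E\cdot V+\frac{2(n+1)}n\big(Jy-X^2+Xy\big)\Big\rangle.
\end{split}
\end{equation}
Integrating $\re\nabla_\alpha(e^fyf^\alpha)$ and using (\ref{grady}), we also have
\begin{equation}\label{I2}
0=\Big\langle H\cdot U+F\cdot V+\frac{n+1}nXy-\frac1ny^2\Big\rangle.
\end{equation}
Subtract $\frac{n+2}n$ times (\ref{I2}) from (\ref{I1}) and complete the squares in $H$ and $F$. The remaining coefficient of $y^2$ is $\frac{n+2}{n^2}-\frac1{n^2}-\frac{n+2}{4n^3}=\frac{4n^2+3n-2}{4n^3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Integrating (\ref{Q}) by parts against $w$, we find
\[
\begin{split}
-n(n+2)\langle Q\rangle=\Big\langle&(n+1)^2JX-B\cdot(H+U)+\frac{(n-1)(n+2)}2|B|^2\\
&+\frac{(n+1)(n+2)}2|E|^2-\frac{(n-1)(n+1)^2(n+2)}{2n}J^2\Big\rangle.
\end{split}
\]
We add $\frac1{n+1}$ times the identity of Lemma \ref{bochner}, discard the square containing $F$, and use
\[
\frac1{n+1}\Big|H-\frac Un\Big|^2-B\cdot H\geqslant-\frac{n+1}4|B|^2-\frac1nB\cdot U.
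\]
Put $j=\kappa J$. The equation for $w$ says that $X=j-W$. We obtain $-n(n+2)\langle Q\rangle\geqslant\langle I\rangle$, where
\[
\begin{split}
I={}&a_1j^2+a_2|B|^2+a_3|E|^2-\frac{2(n-2)}njW-\frac2nW^2\\
&+\Big(b_1j-\frac{n-2}{n^2}W\Big)y-\frac1nB\cdot U+\frac{n+2}{n+1}E\cdot V+\frac{y^2}{4D}
\end{split}
\]
and
\begin{gather*}
a_1=\frac{2(n-1)(n^2+n-1)}{n(n+1)^2},\qquad a_2=\frac{2n^2+n-5}4,\qquad a_3=\frac{(n+1)(n+2)}2,\\
b_1=\frac{n-2}{n^2}+\frac4{n(n+1)^2},\qquad D=\frac{n^3(n+1)}{4n^2+3n-2}.
\end{gather*}

It remains to bound $I$ from below at each point. Let $S=a_1j^2+a_2|B|^2+a_3|E|^2$ and
\[
b_2=\frac1n+\frac{2(n-2)}{3n^2},\quad b_3=\frac{n+2}{n+1}\sqrt{\frac{n-1}n}+\frac{2(n-2)}{3n^2},\quad\omega=\frac23\sqrt{\frac1{a_2}+\frac1{a_3}}.
\]
By the hypothesis on $W$, the second line of $I$ is at least
\[
-\big(b_1|j|+b_2|B|+b_3|E|\big)y+\frac{y^2}{4D}\geqslant-D\big(b_1|j|+b_2|B|+b_3|E|\big)^2\geqslant-DS\sum_{i=1}^3\frac{b_i^2}{a_i}.
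\]
We also have $W^2\leqslant\omega^2(a_2|B|^2+a_3|E|^2)$, and hence $2|jW|\leqslant\omega a_1^{-1/2}S$. Therefore $I\geqslant(1-\sigma_n)S$, where
\[
\sigma_n=\frac{n-2}n\frac\omega{\sqrt{a_1}}+\frac2n\omega^2+D\sum_{i=1}^3\frac{b_i^2}{a_i}.
\]
We finish by checking that $\sigma_n<1$.

If $n=2$, then $(a_i)=(\frac59,\frac54,6)$, $(b_i^2)=(\frac4{81},\frac14,\frac89)$, $D=\frac65$ and $\omega^2=\frac{58}{135}$. Thus
\[
\sigma_2=\frac{58}{135}+\frac65\cdot\frac{59}{135}=\frac{644}{675}.
\]

If $n=3$, then $(a_i)=(\frac{11}{12},4,10)$, $b_1=\frac7{36}$, $b_2=\frac{11}{27}$, $b_3<\frac{11}{10}$, $D=\frac{108}{43}$ and $\omega^2=\frac7{45}$. Thus $\sigma_3<0.14+0.11+0.52$.

If $n\geqslant4$, we use the elementary bounds
\begin{gather*}
a_1\geqslant\frac{2(n-1)^2}{n^2},\qquad a_2\geqslant\frac{n^2-1}2,\qquad\omega\leqslant\frac4{3n},\qquad D\leqslant\frac{3n^2}{11},\\
b_1\leqslant\frac{n-1}{n^2},\qquad b_2\leqslant\frac13,\qquad b_3\leqslant1+\frac7{6n}.
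\end{gather*}
They show that $n^2b_i^2/a_i$ is at most $\frac12$, $\frac14$ and $2$ for $i=1,2,3$ respectively. Hence
\[
\sigma_n\leqslant\frac{n-2}{n(n-1)}+\frac{32}{9n^3}+\frac34\leqslant\frac16+\frac1{18}+\frac34=\frac{35}{36}.\qedhere
\]
\end{proof}

\section{Positivity of the CR Paneitz operator}
In Riemannian geometry, positivity of the Paneitz operator is proved by using the Bochner formula to remove the Ricci tensor from the energy \cite{Gur99,XY01,GM15}. We follow the same plan. Here some torsion and Ricci terms remain and $J$ has no sign. We control these terms by Proposition \ref{key} and Kato's inequality.

\begin{proposition}\label{pos}
Suppose that $Q\geqslant0$ and $L\geqslant0$. There is $\epsilon_n>0$ such that, for all smooth $f$,
\[
\int fP_2f\geqslant\epsilon_n\int(\Delta f)^2+\frac{n-1}2\int Qf^2.
\]
\end{proposition}

\begin{proof}
We claim that every Lipschitz function $v$ satisfies
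\begin{equation}\label{spec}
\int|\partial v|^2+\int\Big(\kappa J-\frac23|B|-\frac23|E|\Big)v^2\geqslant0.
\end{equation}
This is clear if $J$, $B$ and $E$ vanish identically. Otherwise, for $\delta>0$, consider the smooth function
\[
W=\frac23\left(\frac{|B|^2}{\sqrt{|B|^2+\delta}}+\frac{|E|^2}{\sqrt{|E|^2+\delta}}\right).
\]
Since $Q\geqslant0$, Proposition \ref{key} shows that the first eigenvalue of $L-tW$ is nonzero for every $t\in[0,1]$. It is continuous in $t$ and nonnegative at $t=0$, so it is positive at $t=1$. Letting $\delta\to0$ proves (\ref{spec}).

Contracting (\ref{divH}) and (\ref{divF}) with $f^\alpha$ and integrating, we get
\begin{align*}
0&=\int\Big(|H|^2-x^2-\frac{n+2}n\tau^2-B\cdot U+(n+2)E\cdot V+\frac{2(n+1)}nJy\Big),\\
0&=\int\Big(\frac n{n-1}|F|^2-x^2+\tau^2+nB\cdot U\Big).
\end{align*}
Add $s$ times the first identity and $t$ times the second to (\ref{energy}). Then $\int fP_2f-\frac{n-1}2\int Qf^2=\int(I_1+I_2)$, where
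\begin{align*}
I_1&=s|H|^2+\frac{nt}{n-1}|F|^2+(1-s-t)x^2+\Big(t-\frac{n+2}ns-\frac1{n^2}\Big)\tau^2,\\
I_2&=\frac{n+1}n(n-1+2s)Jy+(nt-s-1)B\cdot U+\big((n+2)s-1\big)E\cdot V.
\end{align*}
We choose $s$, $t$ and two further constants $r$, $K$ as follows:
\[
(s,t,r,K)=\begin{cases}\big(\frac16,\frac{17}{24},\frac18,\frac49\big),&n=2,\\[3pt]
\big(\frac1{n+2},\frac{3n+4}{3n^2},\frac1{3n^2},\frac2{n+2}\big),&n\geqslant3.\end{cases}
\]
In both cases the coefficient of $Jy$ is $K\kappa$. The coefficients of $B\cdot U$ and $E\cdot V$ are $\frac14$ and $-\frac13$ if $n=2$, and $\frac{n+8}{3n(n+2)}$ and $0$ if $n\geqslant3$. Since $|U|=y$, and $|V|=y/\sqrt2$ when $n=2$, it follows that
\begin{equation}\label{low2}
I_2\geqslant K\Big(\kappa J-\frac23|B|-\frac23|E|\Big)y.
\end{equation}
In $I_1$, the coefficients of $x^2$ and $\tau^2$ are at least $r$. Let $v=\sqrt y$. Since $F$ is Hermitian and trace-free, (\ref{grady}) gives almost everywhere
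\[
4|\partial v|^2\leqslant\Big(|H|+\sqrt{\tfrac{n-1}n}\,|F|+\tfrac1n\sqrt{x^2+\tau^2}\Big)^2\leqslant\Big(\frac1s+\frac{(n-1)^2}{n^2t}+\frac1{n^2r}\Big)I_1.
\]
The last bracket equals $8+\frac6{17}$ if $n=2$, and is less than $(n+2)+(n-1)+3$ if $n\geqslant3$. So it is strictly less than $4/K$, and $I_1\geqslant K|\partial v|^2+\epsilon_nx^2$ for some $\epsilon_n>0$. We add this to (\ref{low2}), integrate, and apply (\ref{spec}).
\end{proof}

\section{The strong maximum principle}
For a positive function $\phi$ we write $\phi=e^{\frac{n-1}2\Upsilon}$ and $\hat\theta=e^\Upsilon\theta$. Let $\lambda(\phi)$ be the first eigenvalue of the operator $\hat L$ associated with $\hat\theta$. By (\ref{change}),
\begin{equation}\label{form}
\int v\hat Lv\,d\hat\zeta=\int\Big(|\partial v|^2+\kappa\Big(J-\Delta\Upsilon-\frac n2|\partial\Upsilon|^2\Big)v^2\Big)e^{n\Upsilon}d\zeta.
\end{equation}
Fix $q>2n+2$. Functions in $S^{3,q}(N)$ have two continuous horizontal derivatives, and in particular are $C^1$. Thus (\ref{form}) defines $\lambda$ as a continuous function on the positive elements of $S^{3,q}(N)$. The sign of $\lambda(\phi)$ is unchanged when $\phi$ is multiplied by a positive constant.

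The first lemma shows that the condition $\lambda\geqslant0$ prevents the conformal factor from degenerating.

\begin{lemma}\label{nozero}
Let $\phi_i$ be smooth positive functions with $\lambda(\phi_i)\geqslant0$. Suppose that $\phi_i$ converges almost everywhere to a finite function $\phi$ which is positive on a set of positive measure. Then $\phi^{-(2n+2)}\in L^1(N)$. In particular, $\phi>0$ on every open set on which it is $C^1$.
\end{lemma}

\begin{proof}
Take $v=e^{-\sigma\Upsilon_i}$ in (\ref{form}) and integrate by parts:
\begin{equation}\label{cacc}
\Big(\sigma(\kappa-\sigma)+\kappa\Big(\sigma-\frac n2\Big)\Big)\int e^{(n-2\sigma)\Upsilon_i}|\partial\Upsilon_i|^2\leqslant\kappa\int Je^{(n-2\sigma)\Upsilon_i}.
\end{equation}
The constant on the left is positive for $\frac n2\leqslant\sigma\leqslant\kappa$.

With $\sigma=\frac n2$ we see that $\int|\partial\Upsilon_i|^2$ is bounded. Let $m_i$ be the mean of $\Upsilon_i$. By the Poincar\'e inequality and the compactness of $S^{1,2}\hookrightarrow L^2$, a subsequence of $\Upsilon_i-m_i$ has a finite limit almost everywhere. Since $\Upsilon_i$ has a finite limit on a set of positive measure, $m_i$ converges along this subsequence. Hence $\phi>0$ almost everywhere.

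With $\sigma=\frac12(n^2+n-1)$, inequality (\ref{cacc}) shows that $h_i=\phi_i^{-(n+1)}$ satisfies $\|h_i\|_{S^{1,2}}\leqslant C\|h_i\|_2$. So $h_i/\|h_i\|_2$ is precompact in $L^2$. If $\|h_i\|_2\to\infty$ along a subsequence, these unit vectors would tend to zero almost everywhere, which is impossible. Thus $\|h_i\|_2$ is bounded, and Fatou's lemma gives the first assertion.

Near a zero at which $\phi$ is $C^1$, it is bounded by a multiple of the Riemannian distance to that point. As $\dim N=2n+1$, this contradicts the integrability of $\phi^{-(2n+2)}$.
\end{proof}

Next we construct a contact form satisfying (\ref{good}). For $\phi>0$, define
\[
\M\phi=-\Delta\phi-\mu\frac{|\partial\phi|^2}\phi+\nu J\phi,\qquad\mu=\frac{\kappa-n+1}{(n-1)(\kappa-1)},\quad\nu=\frac{(n-1)\kappa}{2(\kappa-1)}.
\]
Note that $0<\mu\leqslant1$, that $\nu>0$, and that $\M$ is homogeneous of degree one. The constants are chosen so that, by (\ref{change}),
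\begin{equation}\label{M}
\M\phi=\frac{n-1}{2(\kappa-1)}\,\phi^{\frac{n+3}{n-1}}\,\hat L\big(e^{-\Upsilon}\big).
\end{equation}

\begin{lemma}\label{apriori}
Let $0\leqslant t\leqslant\Lambda$ and $g\in C^\infty(N)$. Let $\phi\in S^{3,q}(N)$ be a positive solution of $P_2\phi+t\M\phi=g$. Then $\phi$ is smooth, and:
\begin{enumerate}
\item $\|\phi\|_{S^{4,q}}\leqslant C(\|g\|_q+\|\phi\|_2)$, where $C$ depends only on $(N,\theta)$, $q$ and $\Lambda$;
\item if $g\geqslant0$ and $g\not\equiv0$, then $\lambda(\phi)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\phi\in S^{m,q}$ with $m\geqslant3$, then $\M\phi\in S^{m-2,q}$ and so $\phi\in S^{m+2,q}$. Hence $\phi$ is smooth.

For (1) we use an integration by parts in the spirit of \cite{LV95}. For a real horizontal vector field $Z$,
\[
\int\frac{|Z\phi|^{2q}}{\phi^q}=\frac1{q-1}\int\frac{|Z\phi|^{2q-2}}{\phi^{q-1}}\Big((2q-1)Z^2\phi+(\operatorname{div}Z)Z\phi\Big).
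\]
Apply H\"older's inequality, and sum over finitely many fields which span the contact distribution. This gives $\|\phi^{-1}|\partial\phi|^2\|_q\leqslant C\|\phi\|_{S^{2,q}}$, with $C$ independent of $\phi$. By (\ref{Lq}),
\[
\|\phi\|_{S^{4,q}}\leqslant C\big(\|g\|_q+\|\phi\|_{S^{2,q}}\big).
\]
Since $S^{4,q}\hookrightarrow S^{2,q}$ is compact, we have $\|\phi\|_{S^{2,q}}\leqslant\epsilon\|\phi\|_{S^{4,q}}+C(\epsilon)\|\phi\|_2$ for every $\epsilon>0$, and (1) follows.

For (2), use (\ref{cov}) and (\ref{M}) to write the equation as
\[
\hat Q+\frac t{\kappa-1}\hat L\big(e^{-\Upsilon}\big)=\frac2{n-1}\phi^{-\frac{n+3}{n-1}}g.
\]
If $\lambda(\phi)=0$, there is $w>0$ with $\hat Lw=0$. Integrating against $w\,d\hat\zeta$ gives $\int w\hat Q\,d\hat\zeta>0$. This contradicts Proposition \ref{key} for $\hat\theta$.
\end{proof}

\begin{proposition}\label{start}
If $Y_1(N)\geqslant0$ and $Y_2(N)\geqslant0$, then some contact form satisfies (\ref{good}).
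\end{proposition}

\begin{proof}
Rescaling by the first eigenfunction of $P_1$, we may assume that $J\equiv0$ or $J>0$. If $J\equiv0$, then $\int Q\geqslant0$ because $P_2\geqslant0$, and (\ref{Q}) forces $B=0$ and $E=0$. Thus $Q\equiv0$ and $L=-\Delta\geqslant0$.

Assume now that $J>0$. Choose $\Lambda>0$ so large that $g=P_21+\Lambda\nu J$ is positive. We consider the equations
\begin{equation}\label{path}
P_2\phi+t\M\phi=g,\qquad0<t\leqslant\Lambda,
\end{equation}
in the open set $\Omega=\{\phi\in S^{3,q}(N);\ \phi>0,\ \lambda(\phi)>0\}$.

\emph{Step 1: compactness.} Integrating (\ref{path}) and using $\mu>0$, we get $\int g\leqslant C\int\phi$. Multiplying (\ref{path}) by $\phi$ and using $P_2\geqslant0$ and $\mu\leqslant1$, we get $t\nu\int J\phi^2\leqslant\int g\phi$. So every positive solution satisfies
\begin{equation}\label{L2}
C^{-1}\leqslant\|\phi\|_2\leqslant Ct^{-1}.
\end{equation}
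Fix $t_0\in(0,\Lambda)$, and let $(t_i,\phi_i)\in[t_0,\Lambda]\times\Omega$ be solutions. By Lemma \ref{apriori}(1), a subsequence converges in $\R\times S^{3,q}$ to some $(t,\phi)$. By (\ref{L2}), $\phi\not\equiv0$, so Lemma \ref{nozero} gives $\phi>0$. Hence $\phi$ solves (\ref{path}) and $\lambda(\phi)\geqslant0$. By Lemma \ref{apriori}(2), $\phi\in\Omega$. Thus the set of solutions in $[t_0,\Lambda]\times\Omega$ is compact.

\emph{Step 2: the equation at $t=\Lambda$.} The constant $1$ is a solution, and it lies in $\Omega$ because $J>0$. Let $\phi=1+v$ be any positive solution. Subtracting the two equations and multiplying by $v$ gives
\[
\int vP_2v+\Lambda\int\Big(\Big(1-\mu+\frac\mu\phi\Big)|\partial v|^2+\nu Jv^2\Big)=0.
\]
Hence $v=0$. The linearization at $1$ is $P_2+\Lambda(-\Delta+\nu J)$, which is positive definite. So the solution is unique and nondegenerate.

\emph{Step 3: the degree.} Write (\ref{path}) as
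\[
\phi=\mathcal K_t\phi:=(P_2+1)^{-1}(g+\phi-t\M\phi).
\]
Let $\Omega_M=\{\phi\in\Omega;\ \|\phi\|_{S^{3,q}}<M,\ \min\phi>M^{-1}\}$. On $\overline{\Omega}_M$ the map $\M$ is continuous and bounded into $L^q$, and $(P_2+1)^{-1}:L^q\to S^{3,q}$ is compact. So $\mathcal K_t$ is a compact homotopy. A fixed point in $\overline\Omega_M$ lies in $\Omega$ by Lemma \ref{apriori}(2). By Step 1, if $M$ is large there is then no fixed point on $\partial\Omega_M$ for $t\in[t_0,\Lambda]$. By Step 2, the Leray--Schauder degree of $\mathrm{Id}-\mathcal K_t$ on $\Omega_M$ is $\pm1$. Since $t_0$ is arbitrary, (\ref{path}) has a solution $\phi_t\in\Omega$ for every $t\in(0,\Lambda]$.

\emph{Step 4: the limit $t\to0$.} Put $a_t=\|\phi_t\|_2^{-1}$, which is bounded by (\ref{L2}). The function $\psi_t=a_t\phi_t$ solves $P_2\psi_t+t\M\psi_t=a_tg$. By Lemma \ref{apriori}(1), along a sequence $t\to0$ we have $a_t\to a\geqslant0$ and $\psi_t\to\psi$ in $S^{3,q}$, with $\|\psi\|_2=1$. Lemma \ref{nozero} gives $\psi>0$. Hence $P_2\psi=ag\geqslant0$, $\psi$ is smooth, and $\lambda(\psi)\geqslant0$. The form $\psi^{\frac2{n-1}}\theta$ satisfies (\ref{good}).
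\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
One implication is Proposition \ref{start}. Conversely, let $\theta$ satisfy (\ref{good}). Then $P_2\geqslant0$ by Proposition \ref{pos}, and
\[
P_1=\frac n{2\kappa}L-\Big(1-\frac n{2\kappa}\Big)\Delta\geqslant\frac n{2\kappa}L\geqslant0.
\]
Proposition \ref{pos} also shows that every element of $\ker P_2$ is constant. If $Q\equiv0$, the constants do lie in the kernel, and $Y_2(N)=0$. If $Q\not\equiv0$, the kernel is trivial, so $Y_2(N)>0$. In that case $L>0$ by Proposition \ref{key}, and so $Y_1(N)>0$.
\end{proof}

As in \cite{GM15}, we now join a given supersolution to the constants by a segment.

\begin{proof}[Proof of Theorem \ref{smp}]
By CR covariance, (1) and (2) do not depend on the contact form. We take $\theta$ as in (\ref{good}). Since $Y_2(N)>0$, we have $P_21\geqslant0$ and $P_21\not\equiv0$. Hence $\lambda(1)>0$ by Lemma \ref{apriori}(2).

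Let $P_2u\geqslant0$ with $u\not\equiv0$. Then $P_2u\not\equiv0$. Put $s_0=\max\{0,-\min u\}$. For $s>s_0$, the function $u+s$ is positive and $P_2(u+s)\geqslant P_2u$. So $\lambda(u+s)\neq0$ by Lemma \ref{apriori}(2) with $t=0$. Since $(u+s)/s\to1$ as $s\to\infty$, we conclude that $\lambda(u+s)>0$ for all $s>s_0$.

The function $u+s_0$ is not identically zero, because $P_2(u+s_0)\geqslant P_2u$. By Lemma \ref{nozero} it is therefore positive. This forces $s_0=0$ and $u>0$, which proves (1). Moreover $\lambda(u)\geqslant0$, and hence $\lambda(u)>0$ by Lemma \ref{apriori}(2). By (\ref{cov}), every contact form with nonnegative $Q$-curvature arises from such a $u$. This proves (3).

Fix $\xi\in N$, and let $g_i\geqslant0$ be smooth functions with integral one whose supports shrink to $\xi$. We have just seen that $u_i=P_2^{-1}g_i$ is positive and $\lambda(u_i)>0$. Away from $\xi$, $u_i$ converges to the smooth function $G(\xi,\cdot)$, which is not identically zero. Now (2) follows from Lemma \ref{nozero}.
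\end{proof}

\section{Existence of minimizers}
We begin with the spherical case. Suppose that $N$ is spherical and $Y_2(N)>0$. Fix $\xi_0\in N$ and identify a neighborhood of $\xi_0$ with a neighborhood of $0$ in $\H^n$. Choose $\theta$ equal to $\theta_c$ there. Near $(\xi_0,\xi_0)$ we can write
\begin{equation}\label{expand}
\gamma_2G(\xi,\eta)=\rho(\eta^{-1}\xi)^{2-2n}+m(\xi,\eta)
\end{equation}
with $m$ smooth. Indeed, if $\chi$ is a cutoff function equal to $1$ near $\xi_0$, then $m(\cdot,\eta)=-P_2^{-1}\big([P_2,\chi]\rho(\eta^{-1}\cdot)^{2-2n}\big)$ near $\xi_0$.

The next result is a CR version of the positive mass theorem of Humbert and Raulot \cite{HR09}. The comparison with a power of the Green function of $P_1$ follows \cite{HR09,HY16}. No positive mass theorem for $P_1$ is needed.

\begin{proposition}\label{mass}
Suppose that $N$ is spherical, $Y_1(N)>0$ and $Y_2(N)>0$. If $N$ is not CR equivalent to $S^{2n+1}$, then $m(\xi_0,\xi_0)>0$.
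\end{proposition}

\begin{proof}
We write $O(\rho^a)$ for a function whose horizontal derivatives of each order $l\geqslant0$ are bounded by $C_l\rho^{a-l}$. Let $\Gamma$ solve $P_1\Gamma=\gamma_1\delta_{\xi_0}$. It is positive because $Y_1(N)>0$, and near $\xi_0$ it equals $\rho^{-2n}+h$ with $h$ smooth. Put $\phi=\Gamma^{\frac{n-1}n}$. Then $\phi=\rho^{2-2n}+O(\rho^2)$, so
\[
P_2\phi=\gamma_2\delta_{\xi_0}+\Psi,\qquad\Psi=O(\rho^{-2}).
\]
Since $\Psi\in L^r$ for all $r<n+1$, we have $\Psi\in L^2$, and $P_2^{-1}\Psi$ is continuous. From $\gamma_2G(\xi_0,\cdot)=\phi-P_2^{-1}\Psi$ we obtain $m(\xi_0,\xi_0)=-(P_2^{-1}\Psi)(\xi_0)$, and therefore
\begin{equation}\label{m1}
\gamma_2m(\xi_0,\xi_0)=-\gamma_2\int G(\xi_0,\cdot)\Psi=-\int\phi\Psi+\int\Psi P_2^{-1}\Psi\geqslant-\int\phi\Psi.
\end{equation}

On $\hat N=N\setminus\{\xi_0\}$ consider $\hat\theta=\phi^{\frac2{n-1}}\theta=\Gamma^{\frac2n}\theta$. Then $\hat J=0$, and $\phi\Psi\,d\zeta=\frac{n-1}2\hat Q\,d\hat\zeta$ by (\ref{cov}). The CR inversion carries $\rho^{-4}\theta_c$ to $\theta_c$. So in inverted coordinates $\hat\theta=(1+O(\rho^{-2n}))\theta_c$ as $\rho\to\infty$, and $\hat B=O(\rho^{-2n-2})$ by (\ref{change}). The integral of $\hat\nabla^\alpha\hat\nabla^\beta\hat B_{\alpha\beta}$ against a cutoff function at scale $\rho=r$ is thus $O(r^{-2})$. It follows from (\ref{Q}) and (\ref{m1}) that
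\[
\gamma_2m(\xi_0,\xi_0)\geqslant\frac{n-1}{4n}\int_{\hat N}\Big((n-1)|\hat B|^2+(n+1)|\hat E|^2\Big)d\hat\zeta .
\]

Suppose that $m(\xi_0,\xi_0)\leqslant0$. Then the torsion and the Ricci tensor of $\hat\theta$ vanish. The Chern tensor vanishes because $N$ is spherical, so the Tanaka--Webster connection of $\hat\theta$ is flat. The Webster metric of $\hat\theta$ is complete, since near infinity it is uniformly equivalent to that of $\theta_c$. A complete simply connected pseudohermitian manifold with vanishing torsion and curvature is isomorphic to $\H^n$ \cite{Tan69}.

Let $\pi:\tilde N\to N$ be the universal covering and let $\Sigma=\pi^{-1}(\xi_0)$. Then $\tilde N\setminus\Sigma$ is the universal cover of $\hat N$, so it is CR equivalent to $\H^n$. Developing maps are unique up to CR automorphisms of the sphere. Hence the developing map $\tilde N\to S^{2n+1}$ sends $\tilde N\setminus\Sigma$ bijectively onto the complement of a point. A local diffeomorphism which is injective off a discrete set is injective. Thus $\Sigma$ is a single point, and $N=\tilde N$ is CR equivalent to $S^{2n+1}$.
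\end{proof}

\begin{proof}[Proof of Theorem \ref{yamabe}]
If $Y_2(N)=0$, the strict inequality is clear. The minimizers are then the normalized elements of $\ker P_2$, and by Theorem \ref{char} these are nonzero constants for a suitable contact form.

Assume that $Y_2(N)>0$. Then $Y_1(N)>0$ by Theorem \ref{char}. H\"older's inequality and the definition of $Y_2(N)$ give
\begin{equation}\label{dual}
\iint G(\xi,\eta)f(\xi)f(\eta)=\int fP_2^{-1}f\leqslant\frac{\|f\|_{p'}^2}{Y_2(N)},\qquad f\in L^\infty(N).
\end{equation}
We use this dual formulation as in \cite{HY16}.

We first prove the strict inequality. If $N$ is not spherical, Theorem \ref{known}(1) gives a contact form of unit volume with $\frac n2J=Y_1(N)<Y_1(S^{2n+1})$. Taking $1$ as a test function and using (\ref{Q}), we get
\[
Y_2(N)\leqslant\frac{n-1}2\int Q\leqslant\frac{(n^2-1)^2}{n^4}Y_1(N)^2<\frac{(n^2-1)^2}{n^4}Y_1(S^{2n+1})^2=Y_2(S^{2n+1}).
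\]
The last equality follows from Theorem \ref{known}(2), since $B$ and $E$ vanish on the standard sphere.

Suppose next that $N$ is spherical but is not the sphere. By Proposition \ref{mass}, there is a neighborhood $\mathcal O$ of $\xi_0$ such that $m\geqslant c>0$ on $\mathcal O\times\mathcal O$. Let $f_\epsilon$ be as in Theorem \ref{known}(2). Let $f$ equal $f_\epsilon$ on $\mathcal O$ and vanish elsewhere on $N$. The norm $\|f_\epsilon\|_{L^{p'}(\H^n)}$ is independent of $\epsilon$, and for small $\epsilon$
\[
\int_{\mathcal O}f_\epsilon\geqslant c\,\epsilon^{n-1},\qquad\int_{\H^n\setminus\mathcal O}f_\epsilon^{p'}\leqslant C\epsilon^{2n+2}.
\]
By the Euler--Lagrange equation, the convolution of $f_\epsilon$ with $\rho^{2-2n}$ is a fixed multiple of $f_\epsilon^{p'-1}$. So restricting $f_\epsilon$ to $\mathcal O$ lowers the double integral in Theorem \ref{known}(2) by at most $C\epsilon^{2n+2}$. By (\ref{expand}),
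\[
\int fP_2^{-1}f\geqslant\frac{\|f_\epsilon\|^2_{L^{p'}(\H^n)}}{Y_2(S^{2n+1})}-C\epsilon^{2n+2}+c\,\epsilon^{2n-2}>\frac{\|f\|_{p'}^2}{Y_2(S^{2n+1})}
\]
for small $\epsilon$. With (\ref{dual}) this gives $Y_2(N)<Y_2(S^{2n+1})$.

By parts (2) and (3) of Theorem \ref{known}, a minimizer exists in all cases. Let $u$ be any minimizer and put $f=|u|^{p-2}u$. Then $P_2u=Y_2(N)f$ and $\|f\|_{p'}=1$. By Theorem \ref{known}(3) and (\ref{Lq}), $u\in S^{4,r}$ for all $r<\infty$, so $f$ is continuous. Equality holds in (\ref{dual}) for this $f$. If $f$ took both signs, then $|f|$ would violate (\ref{dual}), because $G>0$ by Theorem \ref{smp}. So we may assume that $f\geqslant0$, and then
\[
u(\xi)=Y_2(N)\int G(\xi,\cdot)f>0\qquad\text{for all }\xi\in N.
\]
The nonlinearity is smooth on the range of $u$, so iterating (\ref{Lq}) shows that $u$ is smooth. By (\ref{cov}), $u^{\frac2{n-1}}\theta$ has constant $Q$-curvature.
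\end{proof}

Corollary \ref{GM} follows from Theorems \ref{smp}, \ref{yamabe} and \ref{char}, because $R\geqslant0$ implies $L\geqslant0$.

\section{Two examples}
We first show that Theorem \ref{smp}(3) cannot be improved to the pointwise statement which holds in Riemannian geometry.

\begin{proposition}\label{fail}
For each $n\geqslant2$, there are CR structures on $S^{2n+1}$, arbitrarily close to the standard one, which carry a torsion-free contact form with $R>0$ and $Q>0$, and a second contact form with $Q>0$ and $\min R<0$.
\end{proposition}

\begin{proof}
Fix $\xi_0\in S^{2n+1}$ and a coordinate ball in $\mathbb{CP}^n$ whose closure misses the image of $\xi_0$. Let $g$ be a smooth function supported in this ball, regarded as a $T$-invariant function on the sphere. Consider $\theta_\epsilon=\theta_0+\epsilon\,d^cg$, where $\theta_0$ is the standard form, with the complex structure lifted from $\mathbb{CP}^n$. For small $\epsilon$ this is a torsion-free structure with $R>0$ and $Q>0$. Its curvature is that of the K\"ahler form $d\theta_\epsilon$.

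Let $P_{(\epsilon)}$ be its CR Paneitz operator and let $G_\epsilon$ be the Green function with pole $\xi_0$. Then
\[
G_\epsilon-G_0=-P_{(\epsilon)}^{-1}\big(P_{(\epsilon)}-P_{(0)}\big)G_0
\]
is smooth. It depends smoothly on $\epsilon$, as one sees after fixing the contact distribution by Gray's theorem. Let $v$ be its derivative at $\epsilon=0$. By (\ref{change}), the Webster curvature of $G_\epsilon^{2/(n-1)}\theta_\epsilon$ has the sign of
\[
r_\epsilon=-\Delta G_\epsilon-\frac{|\partial G_\epsilon|^2}{(n-1)G_\epsilon}+\frac{n-1}2JG_\epsilon,
\]
computed with respect to $\theta_\epsilon$. We have $r_0=0$, since $G_0^{2/(n-1)}\theta_0$ is the flat Heisenberg form.

We claim that $\partial_\epsilon r_\epsilon|_{\epsilon=0}\not\equiv0$ for some $g$. Suppose not. Take $g=l^{-4}\chi\cos(ls)$ with $l\to\infty$, where $s$ is a real coordinate and $\chi\not\equiv0$ is a cutoff function. Let $v_l$ be the corresponding function $v$, and let $j_l$ be the first variation of $J$. The linearized K\"ahler scalar curvature has leading term a multiple of $\Delta^2g$. So $j_l=b\chi\cos(ls)+O(l^{-1})$, with $b$ smooth and nowhere zero on the ball.

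By (\ref{energy}) and (\ref{Q}),
\begin{equation}\label{ex1}
P_{(0)}v_l=\frac{(n+1)^2}{n(n+2)}\cdot\frac{n-1}2\Delta(G_0j_l)+e_l,
\end{equation}
where $e_l$ is a fixed linear differential operator of order at most five applied to $g$. The derivatives of $g$ of order at most three tend to zero uniformly. Two horizontal integrations by parts therefore show that $e_l\to0$ in the dual of $S^{2,2}$. Since $j_l\rightharpoonup0$ in $L^2$, it follows that $v_l\rightharpoonup0$ in $S^{2,2}$, and so $v_l\to0$ in $S^{1,2}$. Our assumption $\partial_\epsilon r_\epsilon|_{\epsilon=0}=0$ now gives
\begin{equation}\label{ex2}
\Delta v_l=\frac{n-1}2G_0j_l+o(1)\quad\text{in }L^2(\operatorname{supp}\chi).
\end{equation}

The functions $\psi_l=l^{-2}\chi\cos(ls)$ are $T$-invariant and bounded in $S^{2,2}$. Hence $\int\psi_lP_{(0)}v_l=\int\Delta v_l\,\Delta\psi_l+o(1)$. We test (\ref{ex1}) with $\psi_l$ and (\ref{ex2}) with $\Delta\psi_l$. Since $(n+1)^2\neq n(n+2)$, we obtain $\int G_0j_l\Delta\psi_l\to0$. But this integral tends to $-\frac12\int G_0b\chi^2|\partial s|^2\neq0$. This contradiction proves the claim.

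For such a $g$, and all small $\epsilon$ of a suitable sign, $r_\epsilon$ is negative somewhere. Away from $\xi_0$, $G_\epsilon$ is a smooth limit of functions $u=P_{(\epsilon)}^{-1}f$ with $f$ smooth and positive. These functions are positive by Corollary \ref{GM}. If $u$ is close enough to $G_\epsilon$, then $u^{\frac2{n-1}}\theta_\epsilon$ is the required second form.
\end{proof}

The second example shows that nonnegativity of $P_2$ alone is not enough.

\begin{proposition}\label{neg}
For each $n\geqslant2$ there is $N$ with $Y_1(N)<0\leqslant Y_2(N)$ for which one of the following holds: $Y_2(N)>0$ and the Green function of $P_2$ changes sign, or $Y_2(N)=0$ and every minimizer changes sign.
\end{proposition}

\begin{proof}
Take a product of $n$ compact hyperbolic surfaces, scaled so that $R_{\alpha\bar\beta}=-(n+1)h_{\alpha\bar\beta}$. Let $N$ be the unit circle bundle of its anticanonical bundle. Then $B=0$, $E=0$ and $J=-\frac n2$, so $Y_1(N)<0$. With $c=\frac{n^2-1}4$, (\ref{energy}) and (\ref{Q}) give
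\[
P_2=(-\Delta-c)^2+\frac14T^2 .
\]
The operator $T$ commutes with $\Delta$ and has eigenvalues $i(n+1)l$, $l\in\Z$. The Kohn Laplacian and its conjugate are nonnegative, so $-\Delta\geqslant\frac n2|T|$. On the eigenspaces with $l\neq0$ this gives $-\Delta-c>\frac12|T|$, and hence $P_2>0$. For $l=0$ the operator $P_2$ is a square. Thus $Y_2(N)\geqslant0$.

By shrinking a separating geodesic on one of the surfaces, we arrange that $-\Delta$ has a $T$-invariant eigenfunction with eigenvalue in $(0,c)$. Then $P_2$ has an eigenvalue in $(0,c^2)$, while $P_21=c^2$. If $P_2$ were invertible with $G\geqslant0$, the norm of $P_2^{-1}$ on $L^\infty$ would be $c^{-2}$, a contradiction. Since $\int G(\xi,\cdot)=c^{-2}>0$, $G$ changes sign whenever $P_2$ is invertible. If $P_2$ is not invertible, the minimizers lie in $\ker P_2$ and are therefore orthogonal to the constants.
\end{proof}

\end{document}
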